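\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,fullpage,enumerate}
\usepackage{hyperref}

\newcommand{\C}{\mathbb{C}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\lt}{\mathfrak{t}}
\newcommand{\lu}{\mathfrak{u}}
\newcommand{\la}{\mathfrak{a}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\Com}{\mathfrak{C}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Inv}{\operatorname{Inv}}
\newcommand{\Sym}{\operatorname{Sym}}
\newcommand{\res}{\operatorname{res}}
\newcommand{\ev}{\operatorname{ev}}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{conj}{Conjecture}
\theoremstyle{definition}
\newtheorem{df}[thm]{Definition}

\title{Coulomb branches and the Cachazo--Douglas--Seiberg--Witten conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}

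\begin{document}

\begin{abstract}
We prove the Cachazo--Douglas--Seiberg--Witten conjecture for every simple Lie algebra: the classical chiral ring of pure $\mathcal N=1$ gauge theory is $\C[S]/(S^h)$, where $h$ is the dual Coxeter number. The proof is uniform and includes the types $F_4$, $E_6$, $E_7$ and $E_8$. We obtain $S^h=0$ from the nil-Hecke action on the pure-gauge Coulomb branch. We obtain $S^{h-1}\neq0$ by placing adjoint representations at moving points of a line and extending a homology class across their collisions. As an application, the higher-dimensional Chevalley restriction conjecture of Chen and Ng\^o fails for every simple Lie algebra outside types $A$ and $C$.
\end{abstract}

\maketitle

\section{Introduction}

This paper determines the classical chiral ring of pure $\mathcal N=1$ gauge theory by comparing it with the Coulomb branch of the gauge group.

Let $\g$ be a complex simple Lie algebra of rank $r$ and dual Coxeter number $h$. Let $R=\Lambda(\g^*\oplus\g^*)$, and let $X,Y\in R\otimes\g$ be the two tautological odd elements. Define
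\[
A=R\big/\bigl([X,X],\,[X,Y],\,[Y,Y]\bigr),\qquad S=(X,Y)\in A^\g,
\]
where the ideal is generated by the components of the three brackets and $(\ ,\ )$ is an invariant form. The ring $A^\g$ is the classical chiral ring. Cachazo, Douglas, Seiberg and Witten made the following prediction, which is the classical counterpart of the $h$ vacua of the quantum theory.

\begin{conj}[\cite{CDSW}]\label{conj}
\begin{enumerate}
\item The algebra $A^\g$ is generated by $S$.
\item $S^h=0$.
\item $S^{h-1}\neq0$.
\end{enumerate}
\end{conj}

The classical types were treated in \cite{CDSW,Witten}. Etingof and Kac \cite{EK} related the problem to abelian ideals in a Borel subalgebra and settled type $G_2$; see also \cite{Etingof}. Kumar \cite{Kumar} proved Part~(1) in all types, and reduced Part~(2) to a conjecture about the cohomology of the affine Grassmannian. To our knowledge, Parts~(2) and~(3) have remained open for $F_4$, $E_6$, $E_7$ and $E_8$.

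\begin{thm}[=Theorem~\ref{thm:main}]\label{intro:main}
For every simple Lie algebra $\g$, one has $A^\g\cong\C[S]/(S^h)$.
\end{thm}

\subsection*{The abelian part}
Restricting $X$ and $Y$ to a Cartan subalgebra $\lt$ gives a homomorphism $A\to\Lambda(\lt^*\oplus\lt^*)$. The image of $S^k$ is nonzero exactly when $k\le r$. This proves Part~(3) when $h=r+1$, that is, in types $A$ and $C$. In all other types $h>r+1$, and the remaining powers of $S$ cannot be seen on $\lt$. For $E_8$ they are $S^9,\dots,S^{29}$.

\subsection*{The Coulomb branch and the relation $S^h=0$}
Let $G$ be the compact simply connected group attached to $\g$. Chan and Leung \cite{CL} study the pure-gauge Coulomb branch $\operatorname{Spec}H^G_\bullet(\Omega G)$ of \cite{BFM} by starting from the abelian Coulomb branch $\check T_\C\times\lt$ and closing its coordinate ring under divided differences. Questions about the nonabelian branch then become divisibility questions along root hyperplanes. Their criterion is that $\alpha(a)=0$ should force $\alpha^\vee(t)=1$ at a point $(t,a)$.

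Like them, we use divided differences on the Coulomb branch. For the highest root $\theta$, the criterion corresponds to the regular function
\begin{equation}\label{eq:x}
\frac{\theta^\vee(t)-1}{\theta(a)}\in H^T_\bullet(\Omega G).
\end{equation}
Its image in $H_\bullet(\Omega G)$ is, up to sign, the class $x\in H_2(\Omega G)$ of the Schubert curve. Multiplication by \eqref{eq:x} can be written in terms of divided differences, and the resulting formula shows that every Schubert class of dimension $k$ occurs in $x^k$. We compare this with the following statement. Here $N^k$ is the dual of the part of $A^\g$ of bidegree $(k,k)$, and the abelian Schubert classes are those of Definition~\ref{df:abelian}.

\begin{thm}[=Theorem~\ref{thm:upper}]\label{intro:upper}
There is an injective map $N^k\to H_{2k}(\Omega G)$ whose image lies both in $\C x^k$ and in the span of the abelian Schubert classes. Hence $\dim N^k\le1$ for all $k$, and $N^k=0$ for $k\geq h$.
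\end{thm}

The comparison between $A^\g$ and Schubert classes is due to Kumar \cite{Kumar}; we prove the form of it that we need by direct integration. The formula for multiplication by $x$ is the homology Chevalley rule of Lam and Shimozono \cite{LS}, which rests on work of Peterson. The new step is to play the positivity of this rule against the support condition.

\subsection*{Moving points and the nonvanishing of $S^{h-1}$}
For Part~(3) we must construct a linear functional on $A$.

\begin{thm}[=Theorem~\ref{thm:lower}]\label{intro:lower}
If $1\le k<h$, then $S^k\neq0$ in $A$.
\end{thm}

We replace the $k$ copies of $Y$ in $S^k$ by adjoint representations of $\g[z]$ placed at points $\tau_1,\dots,\tau_k\in\C$. When the points are distinct, the relative Lie algebra homology is a line. The required functional is a generator of this line that is independent of $\tau$. As with Coulomb branches, the problem is thus simple away from a root arrangement, here the hyperplanes $\tau_i=\tau_j$, and the work lies in extending across it. The obstruction vanishes by a bound on Casimir eigenvalues that holds for $k<h$.

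Homology with coefficients at moving points was studied by Teleman \cite{Teleman} and used in \cite{FGT}. The factorization property we need is a form of the level zero case of Teleman's theorem, and we include a short proof. Our gluing complex is an elementary instance of the principle that the primitives of a factorizable object are supported on the diagonal; compare \cite{FG}.

\subsection*{Commuting schemes}
Let $\Com^d\subset\g^d$ be the subscheme defined by $[x_i,x_j]=0$. Chen and Ng\^o \cite{CN} conjectured that the restriction map
\begin{equation}\label{eq:chevalley}
\C[\Com^d]^{\g}\longrightarrow\C[\lt^d]^W
\end{equation}
is always an isomorphism. This is true in type $A$ \cite{Vaccarino}, in type $C$ \cite{CN2}, and for $d=2$ \cite{LNY}.

\begin{thm}[=Theorem~\ref{thm:gram}]\label{intro:gram}
The Gram determinant $\det\bigl((x_i,x_j)\bigr)_{1\le i,j\le d}$ is zero in $\C[\Com^d]$ if and only if $d\geq h$. Consequently, if $\g$ is not of type $A$ or $C$ and $d>r$, then $\C[\Com^d]^\g$ is not reduced and \eqref{eq:chevalley} is not injective.
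\end{thm}

Theorem~\ref{intro:gram} contradicts the assertion in \cite{SXX} that \eqref{eq:chevalley} is an isomorphism for all orthogonal Lie algebras and all $d$. For this reason, Appendix~\ref{app} checks the case $\g=\mathfrak{so}_7$, $d=4$ independently, using only classical invariant theory. A related invariant of $\mathfrak{so}_7$, which involves odd variables and vanishes on the Cartan subalgebra, appears in work of Chang and Lin \cite{ChangLin}.

\section*{Notations}
\begin{itemize}
\item $G$ is a compact simply connected simple group with maximal torus $T$ and Weyl group $W$. The complexified Lie algebras of $G$ and $T$ are $\g$ and $\lt$. A bar denotes conjugation with respect to $\operatorname{Lie}G$. Homology has complex coefficients.
\item The simple roots are $\alpha_1,\dots,\alpha_r$ and the highest root is $\theta$. We write $\theta^\vee=\sum_{i\geq1}a_i\alpha_i^\vee$ and $a_0=1$. The $a_i$ are positive integers with sum $h$.
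\item The invariant form is normalized by $(\theta,\theta)=2$. The Casimir operator acts by $(\lambda,\lambda+2\rho)$ on the irreducible module of highest weight $\lambda$, and $(\theta,\rho)=h-1$.
\item $\widehat W$ is the affine Weyl group, with simple reflections $s_0,\dots,s_r$ and $\alpha_0=\delta-\theta$. The set of minimal representatives of $\widehat W/W$ is $W^0$. For $w\in\widehat W$, $\Inv(w)$ is the set of positive affine roots made negative by $w$. Thus $w\in W^0$ if and only if every root in $\Inv(w)$ has positive $\delta$-coefficient.
\item $\lu_N=z^N\g[z]$ and $\lu=\lu_1$. Unless we speak of $\lt$-weights, \emph{weight} means degree in $z$.
\item Invariants and coinvariants of a locally finite $\g$-module are identified.
\end{itemize}

\section{Commuting tensors and Lie algebra homology}\label{sec:tensors}

We first describe the dual of $A^\g$. For $\mathbf x=x_1\wedge\dots\wedge x_p$, write $\mathbf x_{\hat a}$ and $\mathbf x_{\hat a\hat b}$ for the products with the indicated factors omitted. Define
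\begin{align*}
\beta&:\Lambda^p\g\to\g\otimes\Lambda^{p-2}\g,
&\beta(\mathbf x)&=\sum_{a<b}(-1)^{a+b}[x_a,x_b]\otimes\mathbf x_{\hat a\hat b},\\
\partial_i&:\Lambda^p\g\otimes\g^{\otimes q}\to\Lambda^{p-1}\g\otimes\g^{\otimes q},
&\partial_i(\mathbf x\otimes\mathbf y)&=\sum_a(-1)^a\,\mathbf x_{\hat a}\otimes x_a^{(i)}\mathbf y,
\end{align*}
where $x^{(i)}$ is the adjoint action on the $i$th tensor factor. Put $B^p=\ker\beta\subset\Lambda^p\g$.

The dual of $R^{p,q}$ is $\Lambda^p\g\otimes\Lambda^q\g$, and we regard $\Lambda^q\g$ as the space of antisymmetric tensors in $\g^{\otimes q}$. Up to nonzero scalars, the transposes of multiplication by $[X,X]$, $[Y,Y]$ and $[X,Y]$ are $\beta\otimes1$, $1\otimes\beta$ and $\partial_1$. Therefore
\begin{equation}\label{eq:dual}
\bigl((A^{p,q})^\g\bigr)^*=\{\varphi\in(B^p\otimes B^q)^\g:\partial_1\varphi=0\}.
\end{equation}
We denote this space by $N^k$ when $p=q=k$.

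We will use the following theorem of Garland and Garland--Lepowsky \cite{Garland,GL}; see also \cite[Chapter~3]{KumarBook}.

\begin{thm}\label{thm:GL}
\begin{enumerate}[(i)]
\item In the weight $n$ part of $\Lambda^j\lu$, the eigenspace of the Casimir operator with eigenvalue $2hn$ consists of cycles. It maps isomorphically onto the weight $n$ part of $H_j(\lu)$.
\item The sum over $n$ of these eigenspaces is $\bigoplus V_w$, where $w\in W^0$ runs over the elements of length $j$, and $V_w$ is the $\g$-module generated by the wedge of the root vectors indexed by $\Inv(w)$. The modules $V_w$ are irreducible and pairwise nonisomorphic.
\end{enumerate}
\end{thm}

\begin{df}\label{df:abelian}
An element $w\in W^0$ is \emph{abelian} if every root in $\Inv(w)$ has $\delta$-coefficient $1$. In that case the corresponding root spaces span $z\la_w$ for a subspace $\la_w\subset\g$. We also call the Schubert class indexed by $w$ abelian.
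\end{df}

The weight $k$ part of $\Lambda^k\lu$ is $\Lambda^k(z\g)\cong\Lambda^k\g$. It contains no nonzero boundaries, and its differential is $\pm\beta$. Theorem~\ref{thm:GL} therefore contains the following result of Kostant \cite{Kostant}.

\begin{cor}\label{cor:Kostant}
The space $B^k$ is the eigenspace of the Casimir operator on $\Lambda^k\g$ with eigenvalue $2hk$. It is the direct sum of the $V_w$ with $w$ abelian of length $k$.
\end{cor}

In particular, $(A^{p,q})^\g=0$ for $p\neq q$. Moreover, $B^k$ is stable under conjugation and $\overline{V_w}\cong V_w^*$. So $(B^k\otimes B^k)^\g$ has the basis
\begin{equation}\label{eq:ew}
e_w=\sum_a v_a\otimes\bar v_a\qquad(w\text{ abelian of length }k),
\end{equation}
where $\{v_a\}$ is an orthonormal basis of $V_w$.

The next lemma is known from the theory of abelian ideals; compare \cite{Suter}.

\begin{lem}\label{lem:nonabelian}
For every $k\geq h$, the set $W^0$ contains an element of length $k$ that is not abelian.
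\end{lem}

\begin{proof}
Let $\gamma$ be a long positive root that is not simple. Then $\alpha_j(\gamma^\vee)>0$ for some $j\ge1$, and this number equals $1$ because $\gamma$ is long. So $s_j$ lowers the height of $\gamma^\vee$ by one. Since $\theta^\vee$ has height $h-1$, we obtain indices $j_1,\dots,j_{h-1}\geq1$ for which the roots
\[
\gamma_n=s_{j_1}\cdots s_{j_{n-1}}\alpha_{j_n}
\]
satisfy $\gamma_n(\theta^\vee)=1$ for $n\le h-2$, and $\gamma_{h-1}=\theta$.

Consider the word $w=s_{j_{h-1}}\cdots s_{j_1}s_0$. Read from the right, its associated roots are
\[
\alpha_0=\delta-\theta,\qquad s_0\gamma_n=\delta-\theta+\gamma_n\quad(n\le h-2),\qquad s_0\theta=2\delta-\theta.
\]
They are all positive, so the word is reduced and they form $\Inv(w)$. Hence $w\in W^0$ has length $h$ and is not abelian.

Finally, let $\Lambda_0$ be the basic affine weight. For any $w\in W^0$, the weight $w\Lambda_0$ has positive level, so it is positive on some $\alpha_i^\vee$. Then $s_iw\in W^0$ is longer than $w$, and $\Inv(s_iw)\supset\Inv(w)$. This gives all lengths $k>h$.
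\end{proof}

\section{Divided differences on the Coulomb branch}\label{sec:nilHecke}

Let $LG$ be the smooth loop group and $\Omega G\cong LG/G$ the based loop group. The polynomial loops form a homotopy equivalent subspace, identified with the affine Grassmannian $G_\C[z^{\pm1}]/G_\C[z]$; see \cite[Chapter~8]{PS}. Its Schubert varieties $X_w$, for $w\in W^0$, have complex dimension $\ell(w)$, and their classes form a basis of $H_\bullet(\Omega G)$. We put $x=[X_{s_0}]$.

We recall the nil-Hecke action; see \cite[Chapter~11]{KumarBook} and \cite{Lam}. The ring $H_\bullet^T(\Omega G)$ is a free $\C[\lt]$-module on the equivariant Schubert classes $\xi_w$. Its reduction modulo the augmentation ideal $\m\subset\C[\lt]$ is the Pontryagin ring $H_\bullet(\Omega G)$. The group $\widehat W$ acts on it by left translation, compatibly with the action of its quotient $W$ on $\C[\lt]$. A translation in $\widehat W$ acts as multiplication by the class of the corresponding $T$-fixed point. The root $\alpha_0$ restricts to $-\theta$ on $\lt$. With a suitable sign in the identification $H^2_T(\mathrm{pt})\cong\lt^*$, the operators $D_i=\alpha_i^{-1}(1-s_i)$, for $0\le i\le r$, satisfy
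\begin{equation}\label{eq:Di}
D_i\xi_w=\begin{cases}\xi_{s_iw}&\text{if }s_iw\in W^0\text{ and }\ell(s_iw)>\ell(w),\\0&\text{otherwise.}\end{cases}
\end{equation}

\begin{prop}[\cite{LS}]\label{prop:Chevalley}
For $w\in W^0$, one has $x\cdot[X_w]=\sum a_i[X_{s_iw}]$, where the sum is over those $i\in\{0,\dots,r\}$ with $s_iw\in W^0$ and $\ell(s_iw)>\ell(w)$.
\end{prop}

\begin{proof}
The element $s_0s_\theta$ is a translation, and $s_\theta$ fixes $1$. Hence multiplication by $\xi_{s_0}=D_0(1)$ is the operator
\[
\alpha_0^{-1}(1-s_0s_\theta)=D_0+s_0D_\theta,\qquad D_\theta=\theta^{-1}(1-s_\theta).
\]
The operator $D_\theta$ is $W$-conjugate to some $D_i$ with $i\geq1$, so it lies in the nil-Hecke ring of $W$. Expand it in the standard basis as $D_\theta=\sum_{v\in W}f_vD_v$, where $f_v\in\C[\lt]$ is homogeneous of degree $\ell(v)-1$. Applying both sides to the $i$th fundamental weight gives $f_{s_i}=a_i$. All other coefficients lie in $\m$.

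The reflection $s_0=1-\alpha_0D_0$ acts as the identity modulo $\m$. Therefore $\xi_{s_0}\xi_w\equiv\sum_{i=0}^ra_iD_i\xi_w$ modulo $\m$, and \eqref{eq:Di} finishes the proof.
\end{proof}

\begin{cor}\label{cor:positive}
For every $w\in W^0$ of length $k$, the coefficient of $[X_w]$ in $x^k$ is positive.
\end{cor}

\begin{proof}
Every right factor of a reduced word for $w$ lies in $W^0$, and every $a_i$ is positive.
\end{proof}

\begin{thm}\label{thm:upper}
There is an injective map $N^k\to H_{2k}(\Omega G)$ whose image lies both in $\C x^k$ and in the span of the abelian Schubert classes. Hence $\dim N^k\le1$ for all $k$, and $N^k=0$ for $k\geq h$.
\end{thm}

\section{Proof of Theorem~\ref{thm:upper}}

Let $\omega$ be an $LG$-invariant differential form on $LG/G$. Its value at the base point is a $G$-invariant form on the complexified tangent space $L\g/\g$. Restricting it to $z\g\oplus z^{-1}\g$ gives an element $\res\omega\in R^\g$. The map $\res$ is an algebra homomorphism.

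\begin{lem}\label{lem:integral}
Let $w$ be abelian of length $k$. There is a constant $c_w\neq0$ such that every invariant $2k$-form $\omega$ satisfies
\[
\int_{X_w}\omega=c_w\langle\res\omega,e_w\rangle.
\]
\end{lem}

\begin{proof}
The open cell of $X_w$ is the orbit of $w$ under the Iwahori subgroup. Translate its tangent space at a point $bw$, with $b$ in the Iwahori subgroup, to the base point by $(bw)^{-1}$. The result is the span of the root spaces indexed by $-\Inv(w)$, namely $z^{-1}\bar\la_w\subset\g[z^{\pm1}]/\g[z]$.

Write $bw=\gamma g$, with $\gamma$ a polynomial loop in $G$ and $g\in G_\C[z]$. Translating by $\gamma^{-1}$ instead gives $z^{-1}\operatorname{Ad}_{g(0)}\bar\la_w$. The complexification of the underlying real plane is
\[
z\la\oplus z^{-1}\bar\la\subset L\g/\g,
\]
where $\la$ is a $G_\C$-conjugate of $\la_w$. For the invariant $L^2$-metric, the oriented unit volume element of this plane is $\epsilon_k\,v\otimes\bar v$. Here $v$ is a unit vector in $\Lambda^k\la\subset V_w$, and $\epsilon_k\neq0$ depends only on $k$.

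By Schur's lemma, the $G$-average of $v\otimes\bar v$ is $e_w/\dim V_w$. So the restriction of $\omega$ to the cell is the volume form multiplied by $\epsilon_k\langle\res\omega,e_w\rangle/\dim V_w$. The volume is positive. It is finite because $X_w$ is resolved by a compact Bott--Samelson manifold mapping smoothly to $LG/G$.
\end{proof}

Let $F_1,\dots,F_r$ be basic invariant polynomials on $\g$, of degrees $m_i+1$, where $m_1=1$ and $m_i\geq2$ for $i\geq2$. We regard them as symmetric multilinear forms. If $\vartheta$ is the Maurer--Cartan form of $G$, then the forms $\eta_i=F_i(\vartheta,[\vartheta,\vartheta],\dots,[\vartheta,\vartheta])$ represent exterior generators of $H^\bullet(G)$. Let $\ev:\Omega G\times S^1\to G$ be the evaluation map. The cohomology suspensions
\[
p_i=\int_{S^1}\ev^*[\eta_i]\in H^{2m_i}(\Omega G)
\]
are primitive, and $H^\bullet(\Omega G)=\C[p_1,\dots,p_r]$; see \cite[Section~4.11]{PS}.

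\begin{lem}\label{lem:forms}
Each $p_i$ is represented by a closed invariant form $\omega_i$. For $i\geq2$, it can be chosen so that $\res\omega_i$ maps to zero in $A$.
\end{lem}

\begin{proof}
Let $\mathbb D$ be the closed unit disc, with coordinate $\zeta$ and boundary angle $t$. The Maurer--Cartan form of $LG$ takes values in functions on $S^1$. Extending these functions harmonically to $\mathbb D$ gives an $LG$-invariant connection $\cA$ on the principal $G$-bundle
\[
LG\times\mathbb D\to(LG/G)\times\mathbb D.
\]
Let $\Theta$ be its curvature, and put $\omega_i=\int_{\mathbb D}F_i(\Theta,\dots,\Theta)$. Over $\partial\mathbb D$, the connection is flat in the $LG$ directions, so $\Theta$ is divisible by $dt$. Thus $F_i(\Theta,\dots,\Theta)$ vanishes there, and $\omega_i$ is closed by Stokes' theorem.

On $z\g\oplus z^{-1}\g$ we have $\cA=\zeta X+\bar\zeta Y$, and the Maurer--Cartan equation gives
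\[
\Theta=d\zeta\wedge X+d\bar\zeta\wedge Y+(|\zeta|^2-1)[X,Y].
\]
Hence $\res\omega_i$ is a multiple of $F_i(X,Y,[X,Y],\dots,[X,Y])$. This is zero in $A$ when $m_i\geq2$.

It remains to identify the class of $\omega_i$. Trivialize the bundle by $\Omega G\subset LG$, and consider the connection $\cA'=\chi(|\zeta|)\ev^*\vartheta$, where $\chi=0$ near $0$ and $\chi=1$ near $1$. Over $\partial\mathbb D$, the difference $\cA'-\cA$ is divisible by $dt$, and so is the curvature of every connection on the segment joining them. The Chern--Simons form of this segment therefore vanishes over $\partial\mathbb D$. Replacing $\cA$ by $\cA'$ thus changes $\omega_i$ by an exact form.

The curvature of $\cA'$ is $d\chi\wedge\ev^*\vartheta+\frac12(\chi^2-\chi)\ev^*[\vartheta,\vartheta]$. Since $\int_0^1(\chi^2-\chi)^{m_i}d\chi\neq0$, radial integration gives a nonzero multiple of $\int_{S^1}\ev^*\eta_i$. We rescale $\omega_i$ accordingly.
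\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:upper}]
Using the basis \eqref{eq:ew}, define
\[
\iota:(B^k\otimes B^k)^\g\to H_{2k}(\Omega G),\qquad\iota(e_w)=c_w^{-1}[X_w].
\]
This map is injective, and its image is spanned by abelian Schubert classes. By Lemma~\ref{lem:integral}, every closed invariant $2k$-form satisfies $\langle[\omega],\iota\varphi\rangle=\langle\res\omega,\varphi\rangle$.

Let $\varphi\in N^k$. By Lemma~\ref{lem:forms}, the class $\iota\varphi$ annihilates the ideal $(p_2,\dots,p_r)$. The annihilator of this ideal in $H_{2k}(\Omega G)$ is a line, since the quotient ring is $\C[p_1]$.

The class $x^k$ is represented by the multiplication map $(X_{s_0})^k\to\Omega G$. The pullback of a primitive class under this map is the sum of its pullbacks from the $k$ spheres. It is therefore zero for $p_2,\dots,p_r$, which have degree at least $4$. So $x^k$ lies on the same line, and it is nonzero by Corollary~\ref{cor:positive}. Hence $\iota\varphi=cx^k$ for some $c\in\C$.

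If $k\geq h$, take a nonabelian $w\in W^0$ of length $k$, using Lemma~\ref{lem:nonabelian}. The coefficient of $[X_w]$ is zero in $\iota\varphi$ and positive in $x^k$. Thus $c=0$, and $\varphi=0$.
\end{proof}

\section{Evaluation modules and factorization}\label{sec:factorization}

For a finite-dimensional $\g$-module $E$ and $\tau\in\C$, let $E(\tau)$ be the $\g[z]$-module obtained by evaluation at $\tau$. An \emph{evaluation module} is a finite tensor product of such modules. For an evaluation module $M$, the chain and cochain complexes of the pair $(\g[z],\g)$ are
\[
C_\bullet(M)=(\Lambda^\bullet\lu\otimes M)_\g,\qquad C^\bullet(M)=\Hom_\g(\Lambda^\bullet\lu,M).
\]
We write $H_\bullet(M)$ and $H^\bullet(M)$ for their homology. Translations of $z$ are automorphisms of the pair, so we may translate all the points simultaneously.

Filter $C_\bullet(M)$ by weight. The associated graded complex has homology $(H_\bullet(\lu)\otimes M)_\g$, which is finite-dimensional by Theorem~\ref{thm:GL}(i). Hence $H_\bullet(M)$ and $H^\bullet(M)$ are finite-dimensional. The same theorem gives $H^\bullet(\C)=\C$, concentrated in degree zero.

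The next lemma uses the fact that translations in $\widehat W$ are inner for the loop group. In a similar way, \cite{CL} uses the fact that Weyl reflections are Hamiltonian isotopic to the identity to constrain Lagrangian branes. Cochains are arbitrary linear maps, with no continuity condition.

\begin{lem}\label{lem:weights}
Let $M=\bigotimes_iE_i(\tau_i)$ with all $\tau_i\neq0$. Every class $v\in H^q(\lu_N;M)$ of nonzero $\lt$-weight restricts to zero on $\lu_{N'}$ for sufficiently large $N'$.
\end{lem}

\begin{proof}
Let $\nu$ be the $\lt$-weight of $v$, and choose a root $\alpha$ with $\nu(\alpha^\vee)<0$. Let $e_\alpha$ be a root vector, and let $\gamma$ be the automorphism of $\g[z^{\pm1}]$ given by conjugation with $z^{N\alpha^\vee}$. It fixes $\lt$ and sends $e_\alpha$ to $z^{2N}e_\alpha\in\lu_N$. The module $M$ extends to $\g[z^{\pm1}]$. Its twist by $\gamma$ is identified with $M$ through the operator $\bigotimes_i\tau_i^{N\alpha^\vee}$, which commutes with $\lt$.

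For large $L$, the automorphism $\gamma$ maps the subalgebra $\C e_\alpha\oplus\lu_L$ into $\lu_N$. Hence $\gamma^*v\in H^q(\lu_L;M)$ is the restriction of a class on $\C e_\alpha\oplus\lu_L$, and is therefore killed by $e_\alpha$. It still has $\lt$-weight $\nu$.

The module $H^q(\lu_L;M)$ is the dual of a locally finite $\g$-module, so it is a product of finite-dimensional ones. In such a product, a vector killed by $e_\alpha$ with negative $\alpha^\vee$-eigenvalue is zero. Thus $\gamma^*v=0$. Now choose $N'\geq N$ with $\gamma^{-1}(\lu_{N'})\subset\lu_L$ and pull back by $\gamma^{-1}$.
\end{proof}

\begin{prop}[cf.\ \cite{Teleman}]\label{prop:factorization}
Let $M$ and $M'$ be evaluation modules placed at disjoint sets of points. Then the diagonal $\g[z]\to\g[z]\oplus\g[z]$ induces a quasi-isomorphism
\[
C_\bullet(M'\otimes M)\longrightarrow C_\bullet(M')\otimes C_\bullet(M).
\]
\end{prop}

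\begin{proof}
By duality and finite-dimensionality, it suffices to show that the cup product $H^\bullet(M')\otimes H^\bullet(M)\to H^\bullet(M'\otimes M)$ is always bijective. Group together the factors placed at the same point, and split off one point at a time. After a translation, we are reduced to the case where $M'=E(0)$ and $M$ is as in Lemma~\ref{lem:weights}.

Let $\cH^q_N$ be the space of $\g$-finite vectors in $H^q(\lu_N;M)$. It is a module over $\g[z]/\lu_N$. Put $\cH^q=\varinjlim_N\cH^q_N$. By Lemma~\ref{lem:weights}, $\lt$ acts by zero on $\cH^q$. Since $\lt$ generates $\g[z]$ as an ideal, all of $\g[z]$ acts by zero.

The Hochschild--Serre filtration of $C^\bullet(E(0)\otimes M)$ for the ideal $\lu_N\subset\lu$ has first page
\[
\Hom_\g\bigl(\Lambda^p(\lu/\lu_N),E\otimes\cH^q_N\bigr).
\]
These filtrations increase with $N$. Their union is a filtration that is finite in each degree, and its spectral sequence is the direct limit of theirs. Its first page is
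\begin{equation}\label{eq:E1}
C^p_c(E)\otimes\cH^q,\qquad C^p_c(E)=\varinjlim_N\Hom_\g\bigl(\Lambda^p(\lu/\lu_N),E\bigr),
\end{equation}
with differential acting on the first factor alone.

The complexes $C_c^\bullet(E)$ and $C^\bullet(E(0))$ are the direct sum and the direct product of the same weight components. Only finitely many of these have cohomology, so the inclusion of one in the other is a quasi-isomorphism.

First take $E=\C$. The second page is concentrated in $p=0$, so restriction gives an isomorphism $H^q(M)\to\cH^q$. For general $E$, choose cocycles representing a basis of $H^\bullet(M)$. Cup product with them gives a chain map
\[
C_c^\bullet(E)\otimes H^\bullet(M)\longrightarrow C^\bullet(E(0)\otimes M).
\]
It preserves filtrations if the source is filtered by the degree of its first factor. On first pages it is the identity of $C^p_c(E)$ tensored with $H^q(M)\cong\cH^q$. By \eqref{eq:E1}, it is a quasi-isomorphism.
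\end{proof}

\section{Extension across the diagonals}\label{sec:extension}

Define
\[
Z^j_k=\{\varphi\in(B^j\otimes\g^{\otimes k})^\g:\partial_1\varphi=\dots=\partial_k\varphi=0\}.
\]
Any one of the $k$ equations follows from the others. Indeed, on coinvariants the action of $x_a$ on $\g^{\otimes k}$ equals minus its action on $\mathbf x_{\hat a}$. This gives
\begin{equation}\label{eq:sum}
\partial_1+\dots+\partial_k=-2\,(\wedge\circ\beta)\otimes1,
\end{equation}
where $\wedge:\g\otimes\Lambda^{j-2}\g\to\Lambda^{j-1}\g$ is multiplication. We also use the functional
\[
\det:\Lambda^k\g\otimes\g^{\otimes k}\to\C,\qquad
x_1\wedge\dots\wedge x_k\otimes y_1\otimes\dots\otimes y_k\mapsto\det\bigl((x_a,y_i)\bigr).
\]

\begin{prop}\label{prop:Z}
Let $1\le k<h$. Then $Z^j_k=0$ for $j>k$, and $\det:Z_k^k\to\C$ is an isomorphism.
\end{prop}

We need some preparation. Fix $k$ with $2\le k<h$. Let $P=\C[\tau_1,\dots,\tau_{k-1}]$, give each $\tau_i$ weight one, and set $\tau_k=0$.

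For a set partition $\pi$ of $\{1,\dots,k\}$, let $\g[z]^\pi$ be the direct sum of one copy of $\g[z]$ for each block. It acts on $\g^{\otimes k}\otimes P$: the copy indexed by a block $b$ acts on the factors $i\in b$ by evaluation at $\tau_i$. The chain complex relative to $\g^\pi$ is
\[
C_\pi=\bigl(\Lambda^\bullet(\lu^\pi)\otimes\g^{\otimes k}\bigr)_{\g^\pi}\otimes P.
\]
It is the tensor product over $P$ of the complexes attached to the blocks. Its differential preserves the total weight in $z$ and $\tau$. If $\pi'$ refines $\pi$, the diagonal homomorphism induces a weight-preserving chain map $C_\pi\to C_{\pi'}$. These maps are compatible with composition.

Let $\Sigma$ be the set of partitions with exactly two blocks. For $U\subset\Sigma$, let $\pi(U)$ be the coarsest common refinement of the members of $U$. In particular, $\pi(\varnothing)$ has a single block. The complexes $C_{\pi(U)}$ form a commutative cube. Let
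\[
F=\bigoplus_{U\subset\Sigma}C_{\pi(U)}
\]
be its total complex, in which a $j$-chain of $C_{\pi(U)}$ has degree $j-|U|$.

\begin{lem}\label{lem:acyclic}
The complex $F$ is acyclic in every weight $n\geq k$.
\end{lem}

\begin{proof}
\emph{The fibres away from the origin.} Let $\tau\in\C^{k-1}$ be nonzero. The numbers $\tau_1,\dots,\tau_k$ are not all equal, so some $\sigma\in\Sigma$ has its two blocks placed at disjoint sets of points. Apply Proposition~\ref{prop:factorization} to each block of $\pi(U)$. It shows that $C_{\pi(U)}\to C_{\pi(U\cup\{\sigma\})}$ specializes at $\tau$ to a quasi-isomorphism, for every $U$. These maps are all the edges of the cube in one direction. Hence the fibre of $F$ at $\tau$ is acyclic.

\emph{The fibre at the origin.} The fibre of $C_\pi$ at $0$ has homology
\[
\bigotimes_{b\in\pi}\bigl(H_\bullet(\lu)\otimes\g^{\otimes|b|}\bigr)_\g.
\]
The largest Casimir eigenvalue on $\g^{\otimes m}$ is $(m\theta,m\theta+2\rho)=2hm+2m(m-1)$. By Theorem~\ref{thm:GL}(i), a block of size $m$ therefore contributes only weights at most $m+m(m-1)/h$. Summing over the blocks and using $2\le k<h$, we find that all weights are at most
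\[
k+\frac{k(k-1)}{h}<2k-1.
\]
So the fibre $F_0$ of $F$ at $0$ has finite-dimensional homology, lying in weights at most $2k-2$.

\emph{Conclusion.} As a graded module, $F=F_0\otimes P$. Its differential is that of $F_0$ plus terms which strictly lower the weight of the factor $F_0$. That weight is nonnegative, so the homological perturbation lemma applies. It gives a weight-preserving, $P$-linear homotopy equivalence between $F$ and a complex $F'=H(F_0)\otimes P$. Thus $F'$ is a finite complex of finitely generated free modules, generated in weights at most $2k-2$. Its fibres away from $0$ are acyclic, so $H(F')$ is finite-dimensional by Nakayama's lemma.

Suppose that $H(F')\neq0$, and let $n$ be its largest weight. Tensor $F'$ with the Koszul complex on $\tau_1,\dots,\tau_{k-1}$, and take the part of weight $n+k-1$. The term of Koszul degree $i$ is a sum of copies of the weight $n+k-1-i$ part of $F'$. It is acyclic for $i<k-1$, and it is not acyclic for $i=k-1$. Hence the tensor product has nonzero homology in weight $n+k-1$. On the other hand, it is quasi-isomorphic to the fibre of $F'$ at $0$. Therefore $n+k-1\le2k-2$, that is, $n<k$.
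\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:Z}]
We use induction on $k$. For $k=1$, equation \eqref{eq:sum} gives $Z^j_1=(B^j\otimes\g)^\g$. By Corollary~\ref{cor:Kostant}, this is zero for $j\neq1$. For $j=1$, the invariant form identifies it with $\C$.

Let $2\le k<h$. In $C_\pi$, a chain of weight $j$ has degree at most $j$. Equality holds exactly for the chains in $(\Lambda^j(z\g^\pi)\otimes\g^{\otimes k})_{\g^\pi}$, which are independent of $\tau$. Let $Z^j_\pi$ be the space of cycles of degree $j$ and weight $j$.

Up to signs, the differential of such a chain $\varphi$ is the sum of the terms $\tau_i\partial_i\varphi$ and of one term $\beta\varphi$ for each block. These terms lie in different direct summands. So $\varphi$ is a cycle if and only if it is killed by $\beta$ in each block and by $\partial_1,\dots,\partial_{k-1}$. By \eqref{eq:sum} for the block containing $k$, it is then killed by $\partial_k$ as well. Thus
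\[
Z^j_\pi=\bigoplus_{\sum_b j_b=j}\ \bigotimes_{b\in\pi}Z^{j_b}_{|b|}.
\]

For the partition into singletons, $Z^k_\pi=(Z_1^1)^{\otimes k}=\C$. The refinement map from $Z^k_k$ to this line is $\pm\det$. Now let $\pi$ be any partition with at least two blocks. By the induction hypothesis, $Z^j_\pi=0$ for $j>k$, and refinement to singletons identifies $Z^k_\pi$ with $\C$. Under these identifications, all refinement maps between such partitions are the identity.

We claim that for $j\geq k$ the following sequence is exact:
\begin{equation}\label{eq:glue}
0\longrightarrow Z^j_k\longrightarrow\bigoplus_{|U|=1}Z^j_{\pi(U)}\longrightarrow\bigoplus_{|U|=2}Z^j_{\pi(U)}.
\end{equation}
The weight $j$ part of $F$ is acyclic by Lemma~\ref{lem:acyclic}. It vanishes in degrees above $j$, and in degree $j$ it consists of the $j$-chains of $C_{\pi(\varnothing)}$ alone. An element of the kernel of the first map is a cycle of top degree, so it is zero. An element of the kernel of the second map is a cycle of degree $j-1$, so it is the boundary of a $j$-chain $\varphi$ of $C_{\pi(\varnothing)}$. The component of this boundary at $U=\varnothing$ is zero, which means that $\varphi\in Z^j_k$. This proves the claim.

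For $j>k$, the middle term of \eqref{eq:glue} is zero. For $j=k$, the kernel of the second map is the diagonal copy of $\C$ in $\C^\Sigma$. Both assertions follow.
\end{proof}

\begin{thm}\label{thm:lower}
If $1\le k<h$, then $S^k\neq0$ in $A$.
\end{thm}

\begin{proof}
By Proposition~\ref{prop:Z}, there is a unique $\varphi\in Z^k_k$ with $\det(\varphi)=1$. Permuting the factors of $\g^{\otimes k}$ preserves $Z^k_k$ and multiplies $\det$ by the sign. By uniqueness, $\varphi$ is antisymmetric, so $\varphi\in(B^k\otimes\Lambda^k\g)^\g$.

The Casimir operators of the two factors agree on an invariant tensor. Corollary~\ref{cor:Kostant} therefore gives $\varphi\in B^k\otimes B^k$. By \eqref{eq:dual}, $\varphi$ is a linear functional on $(A^{k,k})^\g$. Finally, pairing with $S^k$ is a nonzero multiple of $\det$ on $\Lambda^k\g\otimes\Lambda^k\g$. Hence $\langle S^k,\varphi\rangle\neq0$.
\end{proof}

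\section{Main theorems}

\begin{thm}\label{thm:main}
For every simple Lie algebra $\g$, one has $A^\g\cong\C[S]/(S^h)$.
\end{thm}

\begin{proof}
By Corollary~\ref{cor:Kostant}, $A^\g$ lies in bidegrees $(k,k)$. By Theorem~\ref{thm:upper}, this component is zero for $k\geq h$ and has dimension at most one for $k<h$. In the latter case it is spanned by the nonzero element $S^k$, by Theorem~\ref{thm:lower}.
\end{proof}

Write $\Gamma_d=\det\bigl((x_i,x_j)\bigr)_{1\le i,j\le d}\in\C[\Com^d]^\g$.

\begin{thm}\label{thm:gram}
One has $\Gamma_d=0$ if and only if $d\geq h$. Consequently, if $\g$ is not of type $A$ or $C$ and $d>r$, then $\C[\Com^d]^\g$ is not reduced and \eqref{eq:chevalley} is not injective.
\end{thm}

\begin{proof}
For a super vector space $V$, put
\[
\mathcal O(V)=\Sym(\g^*\otimes V)\big/(\g^*\otimes\Lambda^2V),
\]
where $\g^*\otimes\Lambda^2V$ is embedded in $\Lambda^2\g^*\otimes\Lambda^2V\subset\Sym^2(\g^*\otimes V)$ by the transpose of the bracket. Then $\mathcal O(\C^d)=\C[\Com^d]$ and $\mathcal O(\C^{0|2})=A$.

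Let $M_n$ be the space of invariant $n$-linear forms on $\g$, modulo the span of those that factor through the bracket of two arguments. It is a representation of the symmetric group $\mathfrak S_n$. The degree $n$ part of $\mathcal O(V)^\g$ is $M_n\otimes_{\mathfrak S_n}V^{\otimes n}$.

Let $Q_d$ be the permutation representation of $\mathfrak S_{2d}$ on perfect matchings. Pairing matched arguments with the invariant form gives a map $Q_d\to M_{2d}$, which induces
\[
\Sym^d(\Sym^2V)=Q_d\otimes_{\mathfrak S_{2d}}V^{\otimes2d}\longrightarrow\mathcal O(V)^\g.
\]
The representation $Q_d$ is the sum of the irreducibles whose Young diagrams have even rows, each occurring once \cite[Section~VII.2]{Macdonald}. Consider the summand of shape $(2^d)$. For $V=\C^d$, it contributes the line spanned by the determinant of the generic symmetric matrix, which maps to $\Gamma_d$. For $V=\C^{0|2}$, only diagrams with at most two columns contribute. So the same summand gives the whole line $\Sym^d(\Sym^2V)$, whose generator maps to $S^d$.

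By Schur's lemma, this summand either injects into $M_{2d}$ or maps to zero. Hence $\Gamma_d=0$ if and only if $S^d=0$. The first assertion now follows from Theorem~\ref{thm:main}.

The Killing pairings of commuting elements of $\g$ depend only on their semisimple parts, and these lie in a common Cartan subalgebra. So $\Gamma_{r+1}$ vanishes at every closed point of $\Com^{r+1}$. It is therefore nilpotent, and it lies in the kernel of \eqref{eq:chevalley}. Outside types $A$ and $C$ we have $r+1<h$, so it is nonzero. Finally, $\Com^{r+1}$ is a retract of $\Com^d$ for $d>r$, so its pullback to $\Com^d$ remains nonzero.
\end{proof}

\appendix
\section{The Gram determinant for \texorpdfstring{$\mathfrak{so}_7$}{so(7)}}\label{app}

We show directly that $\Gamma_4\neq0$ for $\g=\mathfrak{so}_7$, which has rank $3$. By the proof of Theorem~\ref{thm:gram}, we must show that the summand $(2^4)\subset Q_4$ injects into $M_8$.

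Eight skew-symmetric $7\times7$ matrices carry sixteen vector indices. Let $L$ be the space of formal complete contractions of these indices, with skew-symmetry imposed. Its elements are formal multilinear polynomials in traces. Let $\bar L$ be the quotient of $L$ by the expressions obtained from a contraction of seven matrices by substituting a commutator for one of them. Every term of a nonzero such expression contains a trace of length at least three. Hence $Q_4$, which is spanned by the products of four traces of length two, injects into $\bar L$.

By the first and second fundamental theorems for the orthogonal group \cite{Weyl}, $M_8$ is the quotient of $\bar L$ by the following relations. Divide the sixteen indices into two sets of eight, and take the alternating sum of the contractions given by all bijections between the two sets.

For such a relation, each matrix has both indices in the first set, both in the second, or one in each. The relation is invariant under permutations of the matrices within each of these three classes. By Young's rule, the representation of $\mathfrak S_8$ that it generates involves only diagrams with at most three rows. The diagram $(2^4)$ has four rows, so this summand injects into $M_8$.

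\end{document}
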